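\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}

\title{H\"older Continuity for the Thin Film Muskat Problem and
Two-Species Busenberg--Travis Cross-Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two thin fluid layers in a porous medium, or two populations that avoid
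crowding, obey the system $\partial_tu_i=\Div(u_i\nabla(Au)_i)$, $i=1,2$,
where $A$ has positive entries and positive determinant. One eigenvalue of
the diffusion matrix vanishes when either species is absent, and both vanish
at vacuum. We prove that every bounded weak solution is H\"older continuous
up to the no-flux boundary, for all such $A$, in every dimension, and without
smallness or positivity assumptions. Away from vacuum, every spatial exponent
below that of the scalar porous medium equation is attained. In dimensions one
and two, a positive solution stays positive and classical as long as the total
density has no zero, so one layer cannot rupture alone. We also obtain
$L^1$--$L^\infty$ smoothing, solutions with measure data, and uniform
exponential convergence to equilibrium. The proof transfers Bothe's
root-coordinate method for Maxwell--Stefan diffusion to a degenerate system.
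An interlacing root generates an exact left eigen-covector, and its potential
satisfies a scalar equation. This equation reduces the oscillation near vacuum
and eliminates the fast mode elsewhere. The mixing entropy controls the slow
mode, whose blow-up limits solve the porous medium or the heat equation.
\end{abstract}

\section{Introduction and main results}

\subsection{Two thin layers and the degenerate diffusion matrix}

We consider nonnegative solutions $u=(u_1,u_2)$ of
\begin{equation}\label{eq:system}
 \partial_tu_i=\Div(u_i\nabla p_i),\qquad p=Au,\qquad
 a_{ij}>0,\quad \det A>0,
\end{equation}
in a bounded domain $\Omega\subset\R^d$ with no-flux boundary conditions. For
\[
 A=\begin{pmatrix}1+R&R\\ \mu R&\mu R\end{pmatrix},\qquad R,\mu>0,
\]
this is the thin film Muskat problem \cite{EMM}, also used as a model of
seawater intrusion \cite{JM}. The unknowns are then the thicknesses of two
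fluid layers, and $d\in\{1,2\}$. For general $A$, \eqref{eq:system} is the
full-rank version of the Busenberg--Travis population model \cite{BT,CDJ}.

The diffusion matrix $\diag(u)A$ has one eigenvalue of size $s:=u_1+u_2$ and
one of size $\min\{u_1,u_2\}$. The system thus degenerates in two ways. At
\emph{vacuum}, $s=0$, all diffusion stops. At the edge of one layer inside the
other, the ratio of the two diffusion time scales is unbounded. There is no
comparison principle. Solutions need not be $C^1$, since $u_2=0$ gives the
porous medium equation. For that equation, H\"older continuity is a classical
theorem \cite{CF,DF}. We prove its counterpart for \eqref{eq:system}.

\subsection{Main results and proof structure}

The main result is Theorem~\ref{thm:holder}. Every bounded weak solution is
H\"older continuous on $\overline\Omega$ for positive times. The estimate is
scale-invariant and its exponent depends only on $A$ and $d$. On $\{s>0\}$ any
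spatial exponent below the porous medium exponent $\alpha_*(d)$ is admissible.
Here $\alpha_*(1)=1$ and $\alpha_*(2)\ge2/3$.

Both values exceed $1/2$, which leads to Theorem~\ref{thm:positive}. For
$d\le2$, a positive solution remains positive and classical until vacuum
forms. Theorem~\ref{thm:decay} gives $L^1$--$L^\infty$ smoothing and uniform
exponential convergence in all dimensions. In particular, every weak solution
with two positive masses is eventually classical.

The proof of Theorem~\ref{thm:holder} rests on an alternative. On each
intrinsic cylinder, either a scalar function $z(u)$, comparable to $s$, loses
a fixed fraction of its supremum, or $u$ is close in mean to a nonzero
constant state. The first case can be iterated. The second is treated in
Proposition~\ref{prop:eps}. This is the main step, because the constant state
may lie on an axis, where the system is still degenerate.

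\subsection{Relation to existing theory}

Local classical solutions of the thin film Muskat problem with positive data
were obtained by Escher, Matioc and Matioc \cite{EMM}. Global weak solutions
were constructed in \cite{ELM,LM13,AIJM}. The closest results are those of
Lauren\c cot and Matioc \cite{LM22,LM23}. They found a polynomial entropy of
every degree and deduced the existence of bounded weak solutions of
\eqref{eq:system} in all dimensions. Our theorems apply to every solution in
their class. To our knowledge, no modulus of continuity was known for these
solutions. Entropies for two-species systems are constructed from the
eigenvectors of the diffusion matrix in \cite{CJZ}.

The partial regularity theory of Giaquinta and Struwe \cite{GS}, and its
extension to entropy systems by Braukhoff, Raithel and Zamponi \cite{BRZ},
require nondegenerate diffusion. Everywhere regularity has been derived from
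scalar functions of the solution by Caffarelli \cite{Caf}, Wiegner \cite{Wie},
and Le and Nguyen \cite{LN}. Lemma~\ref{lem:alternative} uses their idea that
a strict subsolution which stays near its supremum forces the solution to be
nearly constant. Those arguments conclude by perturbing a uniformly elliptic
or parabolic system, which is not possible here.

\subsection{The root coordinate and the two time scales}

Our starting point is Bothe's global regularity theorem for Maxwell--Stefan
diffusion with additive friction \cite{Bothe}; see also \cite{Bothe3}. We take
three ideas from it. Interlacing roots produce exact left eigen-covectors of
the diffusion matrix. Their potentials obey scalar equations to which
De Giorgi theory applies. The mixing entropy controls the transverse gradients
in these equations.

In \cite{Bothe}, invariant rectangles keep the solution away from the boundary
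of the state space. No such separation is available for \eqref{eq:system}, so
we combine the root coordinate and the entropy differently. Suppose that, at
unit length scale, $u_1\approx1$, $u$ oscillates by $\omega\ll1$, and $u_2$
has size $m\ge\omega$. The entropy bounds $\iint|\nabla u|^2$ by
$C\omega^2/m$ over a time interval of length $1/m$. On most unit time
intervals the source in the equation for $z$ is therefore much smaller than
$\omega$, and $z$ is nearly constant in space. On the long interval, $u_2$
then follows a scalar equation. We make this precise by a blow-up argument in
the manner of L.~Simon \cite{LSimon}.

\subsection{Framework and organization}

Sections~2--4 contain the weak formulation, the root coordinate and the
entropy estimates. Sections~5 and~6 prove H\"older continuity on $C^1$
domains. Sections~7 and~8 treat positivity and long-time behavior on smooth
domains.

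We write $Q_r(t,x)=(t-r^2,t]\times B_r(x)$ and $Q_r=Q_r(0,0)$. The spatial
mean of $f$ over $B_r$ is $(f)_r$. A \emph{state} is a point of
$[0,\infty)^2$. Constants $c,C>0$, including those implicit in $\asymp$, may
always depend on $A$ and $d$.

\section{Weak solutions and the porous medium exponent}

\subsection{Weak formulation and chain rule}

\begin{definition}[Weak solutions]\label{def:weak}
Let $\Omega$ be a bounded $C^1$ domain. A \emph{weak solution} on $(0,T)$ is a
nonnegative function $u$ that belongs to
$L^\infty(J\times\Omega)\cap L^2(J;H^1(\Omega))$ for every compact interval
$J\subset(0,T)$ and satisfies
\[
 \iint\bigl(u_i\partial_t\varphi-u_i\nabla p_i\cdot\nabla\varphi\bigr)=0
 \qquad\text{for }\varphi\in C_c^1((0,T)\times\overline\Omega),\ i=1,2.
\]
\end{definition}

On a smooth bounded domain, every nonnegative bounded initial datum has a
global weak solution with this regularity up to $t=0$ \cite{LM23}.

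To include the boundary in the local analysis, we also consider
\begin{equation}\label{eq:local}
 \partial_tu_i=\Div(u_iK\nabla p_i),
\end{equation}
where $K=K(x)$ is a measurable symmetric matrix with $|K-I|\le1/2$. A
\emph{local solution} in a cylinder is a nonnegative distributional solution
of class $L^\infty\cap L^2H^1$. It has $\partial_tu\in L^2H^{-1}$, and we use
its representative in $C_tL^2_x$. The scaling
\begin{equation}\label{eq:scaling}
 u\longmapsto M^{-1}u(R^2t/M,Rx)
\end{equation}
preserves local solutions and the bound on $|K-I|$.

Near a boundary point, write $\Omega=\{x_d>\psi(x')\}$ with $\nabla\psi$
small. Flatten by $x_d\mapsto x_d-\psi(x')$, which has Jacobian one, and
reflect $u$ evenly. This turns a weak solution into a local solution.
Moreover, $|K-I|\le\eta$ on a ball whose radius depends only on $\Omega$ and
on the prescribed $\eta>0$.

Put $\langle\xi,\xi'\rangle=\xi\cdot K\xi'$. For $\Psi\in C^2(\R^2)$,
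mollification in $x$ gives the distributional identity
\begin{equation}\label{eq:chain}
 \partial_t\Psi(u)-\Div\Bigl(K\sum_i\Psi_iu_i\nabla p_i\Bigr)+\fQ_\Psi=0,
 \qquad
 \fQ_\Psi:=\sum_{i,j}\Psi_{ij}u_i\langle\nabla u_j,\nabla p_i\rangle,
\end{equation}
where subscripts on $\Psi$ denote derivatives. For weak solutions it holds
with $K=I$ and zero boundary flux.

\subsection{The scalar equation}

Let $\nu>0$, and let $0\le w\in L^2_{\rm loc}$ be a distributional solution of
\begin{equation}\label{eq:pme}
 \partial_tw=\tfrac\nu2\Delta w^2\quad\text{in }(-1,0)\times B_1,
 \qquad \operatorname*{ess\,sup}_t\,(w(t))_1\le\Lambda .
\end{equation}
We use three classical facts. The function $w$ is continuous \cite{DK}. It is
bounded on $(-9/16,0)\times B_{3/4}$ by $C(\nu,\Lambda)$ and is locally a
uniform limit of positive smooth solutions \cite[Chapter~1]{DaK}. Finally,
there is $\alpha=\alpha(d)\in(0,1)$ such that \cite{DF}
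\begin{equation}\label{eq:pme-holder}
 |w(t,x)-w(t,x')|\le C(\alpha,\nu,\Lambda)|x-x'|^\alpha
 \quad\text{in }(-1/4,0)\times B_{1/2}.
\end{equation}
Let $\alpha_*=\alpha_*(d)\in(0,1]$ be the supremum of the $\alpha\in(0,1)$ for
which \eqref{eq:pme-holder} holds for all $\nu,\Lambda$ and $w$. Aronson's
local Lipschitz estimate \cite{Aro} gives $\alpha_*(1)=1$. The next lemma is
an endpoint case of B\'enilan's Bernstein estimate \cite{Ben}. It is used only
in Section~7.

\begin{lemma}[The planar exponent]\label{lem:planar}
One has $\alpha_*(2)\ge2/3$.
\end{lemma}

\begin{proof}
By approximation and scaling, it suffices to bound $\nabla w^{3/2}$ in the
interior for smooth solutions $0<w\le1$ of $Lw=P$, where
$L=\partial_t-w\Delta$ and $P=|\nabla w|^2$. We have
\[
 LP=-2w|D^2w|^2+2P\Delta w+2\nabla w\cdot\nabla P.
\]
Let $0\le\zeta\le1$ be a smooth cutoff vanishing near the parabolic boundary.
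Consider a positive maximum of $f=\zeta^2we^wP$. At this point put $b=1+w$ and
take the $x_1$-axis along $\nabla w$. Then
\[
 \frac{\nabla P}P=-b\frac{\nabla w}w+O(1/\zeta),\qquad
 w_{11}=-\frac{bP}{2w}+O(\sqrt P/\zeta).
\]
Also $-2ww_{22}^2/P+2w_{22}\le P/(2w)$ and $L(\log w+w)=(2+w)P/w$. Since
$L\log P=LP/P+w|\nabla P|^2/P^2$, we obtain
\[
 0\le L\log f\le\frac Pw\Bigl(\frac{b^2}2-3b+\frac52+w\Bigr)
   +C\frac{\sqrt P}\zeta+\frac C{\zeta^2}.
\]
The bracket equals $w^2/2-w\le-w/2$. Hence $\zeta^2P\le C$ at the maximum, and
$f\le C$ everywhere.
\end{proof}

\section{The root coordinate}

\subsection{Interlacing and integrability}

Put $g_1=a_{12}/a_{11}$ and $g_2=a_{22}/a_{21}$, so that $0<g_1<g_2$. For a
state $u\ne0$ let $\theta=u_2/s\in[0,1]$. For $\sigma>0$, the covector
$(1,\sigma)$ is a left eigenvector of $\diag(u)A$ precisely when
\begin{equation}\label{eq:root}
 a_{11}(1-g_1/\sigma)\,u_1=a_{21}(g_2-\sigma)\,u_2.
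\end{equation}
Its eigenvalue is $\lambda=a_{11}u_1+\sigma a_{21}u_2$. On $[g_1,g_2]$ the
coefficient on the left increases from zero and the one on the right decreases
to zero, both with nonzero derivative. Thus \eqref{eq:root} has exactly one
root $\sigma=\sigma(\theta)\in[g_1,g_2]$. It is smooth with $\sigma'>0$ on the
closed interval $[0,1]$, and $\sigma<g_2$ if $u_1>0$. Define
\[
 z(u):=sF(\theta),\qquad
 \frac{F'}F=\frac{\sigma-1}{1+(\sigma-1)\theta},\qquad F(1/2)=1,
\]
and $z(0)=0$. Differentiation gives
\begin{equation}\label{eq:dz}
 Dz=\frac{F}{1+(\sigma-1)\theta}\,(1,\sigma),\qquad
 F''=\frac{F\sigma'}{(1+(\sigma-1)\theta)^2}>0.
\end{equation}
Consequently $z\asymp\lambda\asymp s$, $\partial_{u_i}z\asymp1$, and
\begin{equation}\label{eq:flux}
 \sum_i\partial_{u_i}z\;u_i\nabla p_i=\lambda\nabla z .
\end{equation}
The function $z$ is determined by its homogeneity, the direction of $Dz$, and
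its value at $(\frac12,\frac12)$. It is therefore unchanged when the species
are relabeled.

\subsection{The scalar root equation}

\begin{proposition}[A strict subsolution]\label{prop:H}
There is $N=N(A)\ge3$ such that, for every local solution, $H=z(u)^N$ satisfies
\begin{equation}\label{eq:H}
 \partial_tH-\Div(\lambda K\nabla H)=-\fQ_H,\qquad
 \fQ_H\ge cz^{N-1}\bigl(|\nabla z|^2+\theta(1-\theta)z^2|\nabla\theta|^2\bigr).
\end{equation}
Both sides of the inequality are zero where $u=0$.
\end{proposition}

\begin{proof}
For $N\ge3$, $z^N$ extends to a $C^2$ function on $\R^2$. The equation follows
from \eqref{eq:chain} and \eqref{eq:flux}. Since
$\partial_{u_1}z=F-\theta F'$ and $\partial_{u_2}z=F+(1-\theta)F'$,
\begin{equation}\label{eq:Qz}
 \fQ_z=s\theta(1-\theta)F''\,\langle\nabla\theta,\nabla(p_2-p_1)\rangle
 \qquad\text{on }\{u\ne0\}.
\end{equation}
By homogeneity, $p_2-p_1=zW(\theta)$ with $W$ smooth on $[0,1]$. In the
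direction $(-\sigma,1)$ the derivative of $z$ vanishes, that of $\theta$ is
positive, and that of $p_2-p_1$ is
$a_{21}(g_2-\sigma)+a_{11}(\sigma-g_1)>0$. Hence $W'>0$ on $[0,1]$. Insert
$\nabla(p_2-p_1)=zW'\nabla\theta+W\nabla z$ in \eqref{eq:Qz}. Young's
inequality gives
\[
 \fQ_z\ge c\,\theta(1-\theta)z^2|\nabla\theta|^2-C|\nabla z|^2.
\]
Finally,
$\fQ_H=Nz^{N-2}\bigl((N-1)\lambda\langle\nabla z,\nabla z\rangle+z\fQ_z\bigr)$.
Since $\lambda\asymp z$, it remains to choose $N$ large.
\end{proof}

\section{Entropy estimates on the slow time scale}

Set $(\pi_1,\pi_2)=(a_{21},a_{12})$. Then $S=\diag(\pi)A$ is symmetric
positive definite. Fix the exponents
\[
 q=2+\frac1{d+2},\qquad q_*=2+\frac2d,\qquad
 \gamma=q_*\frac{q-1}{q_*-1}=\frac{2(d+1)(d+3)}{(d+2)^2}<2.
\]

\subsection{The localized mixing entropy}

Let $\zeta(t,x)=\vartheta(t)\chi(x)\ge0$ be a smooth cutoff with compact
spatial support that vanishes at the initial time. Following \cite{GS}, we use
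the weighted means $\mu_i(t)=\int\chi^2u_i(t)/\int\chi^2$.

\begin{lemma}[Entropy Caccioppoli inequality]\label{lem:entropy}
Let each $k_i(t)$ be either a positive constant or the maximum of $\mu_i(t)$
and a positive constant. Every local solution satisfies
\begin{multline}\label{eq:entropy}
 \sup_t\sum_i\int\zeta^2\frac{(u_i-k_i)^2}{u_i+k_i}+\iint\zeta^2|\nabla u|^2\\
 \le C\sum_i\iint\Bigl[\Bigl(\frac{|\partial_t\zeta^2|}{k_i}
 +|\nabla\zeta|^2\Bigr)|u_i-k_i|^2
 +|\nabla\zeta|^2k_i^{2-q}|u_i-k_i|^q\Bigr].
\end{multline}
\end{lemma}

\begin{proof}
Apply \eqref{eq:chain} to $(u_i+\epsilon)\log(u_i+\epsilon)-u_i$ and let
$\epsilon\downarrow0$, using $\nabla u_i=0$ almost everywhere on $\{u_i=0\}$.
With $h(a|k)=a\log(a/k)-a+k$, this yields
\[
 \frac{d}{dt}\int\chi^2h(u_i|k_i)
 +\int\chi^2\langle\nabla u_i,\nabla p_i\rangle
 =-\int u_i\log\frac{u_i}{k_i}\,\langle\nabla\chi^2,\nabla p_i\rangle .
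\]
The term $k_i'\int\chi^2(1-u_i/k_i)$ is absent because $k_i'=0$ or $k_i=\mu_i$
at almost every time. Multiply by $\pi_i\vartheta^2$, sum, and use
$\sum_i\pi_i\langle\nabla u_i,\nabla p_i\rangle\ge c|\nabla u|^2$. The claim
follows from Young's inequality and the elementary bounds
\[
 \frac{(a-k)^2}{2(a+k)}\le h(a|k)\le\frac{(a-k)^2}k,\qquad
 a^2\log^2\frac ak\le C\bigl(|a-k|^2+k^{2-q}|a-k|^q\bigr).\qedhere
\]
\end{proof}

\subsection{Control on long cylinders}

\begin{lemma}[Slow-time estimates]\label{lem:slow}
Let $\Lambda\ge1$ and $0<\omega\le m$. Let $u$ be a local solution in
$(-2\Lambda/\omega,0]\times B_2$ such that
\[
 \sup_t\int_{B_2}|u(t)-(u(t))_1|\le\Lambda\omega,\qquad
 m\le\Lambda\bigl((u_i(0))_1+\omega\bigr)\quad(i=1,2).
\]
Then, with constants depending only on $A$, $d$ and $\Lambda$,
\begin{gather}
 (u_i(t))_1+\omega\asymp(u_i(0))_1+\omega
 \qquad\text{for }-\Lambda/\omega\le t\le0,\label{eq:mean}\\
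 m\int_{-\Lambda/(2m)}^0\int_{B_1}
 \Bigl(\frac{|\nabla u|^2}{\omega^2}
 +\frac{|u-(u)_1|^{q_*}}{\omega^{q_*}}\Bigr)\le C.\label{eq:slow}
\end{gather}
\end{lemma}

\begin{proof}
Take $k_i=\max\{\mu_i,\omega\}$ and $V=|u-k|/\omega$. Then
$|k_i-(u_i)_1|\le C\omega$, $k_i\asymp(u_i)_1+\omega$, and
$\sup_t\int_{B_2}V\le C$.

Let $T\in\{\Lambda,\Lambda/2\}$ and $m'\ge\omega$, and suppose that
$k_i\ge cm'$ on $(-2T/m',0]$. By taking a high power of a standard cutoff, we
find $0\le\zeta\le1$ supported in $(-2T/m',0]\times B_2$, equal to one on
$(-T/m',0]\times B_1$, with
$|\partial_t\zeta^2|/m'+|\nabla\zeta|^2\le C\zeta^\gamma$. Combine
\eqref{eq:entropy} with the Gagliardo--Nirenberg inequality
$\|f\|_{q_*}^{q_*}\le C\|\nabla f\|_2^2\|f\|_1^{2/d}$ for $f=\zeta V$. This
gives
\[
 \iint\bigl(\omega^{-2}\zeta^2|\nabla u|^2+(\zeta V)^{q_*}\bigr)
 \le C\iint\zeta^\gamma(V^2+V^q)\le C\iint(V+\zeta^\gamma V^q).
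\]
By the choice of $\gamma$,
\[
 \zeta^\gamma V^q=\bigl((\zeta V)^{q_*}\bigr)^{\gamma/q_*}V^{1-\gamma/q_*}
 \le\epsilon(\zeta V)^{q_*}+C_\epsilon V.
\]
After absorption,
\begin{equation}\label{eq:slow-pre}
 m'\int_{-T/m'}^0\int_{B_1}\bigl(\omega^{-2}|\nabla u|^2+V^{q_*}\bigr)\le C.
\end{equation}

The choice $m'=\omega$, $T=\Lambda$ is always allowed. Fix
$0\le\psi\in C_c^\infty(B_1)$ with integral one, and set
$Y=\int\psi u_i+\omega\asymp k_i$. Since $u_i\le CY(1+V)$, the equation gives
\[
 |Y'|\le CY\int_{B_1}(1+V)|\nabla u|.
\]
By \eqref{eq:slow-pre} and Cauchy--Schwarz, the variation of $\log Y$ on
$[-\Lambda/\omega,0]$ is at most $C$. This proves \eqref{eq:mean}. Now
$m'=m$, $T=\Lambda/2$ is allowed in \eqref{eq:slow-pre}, which proves
\eqref{eq:slow}.
\end{proof}

\section{Regularity near a nonzero state}

For a scalar or vector function $f$, define the excess
\[
 e_f(t,x,r):=\inf_k\ \sup_{t-r^2<t'\le t}\ \frac1{|B_r|}
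 \int_{B_r(x)}|f(t')-k|,
\]
where $k$ ranges over constants. We abbreviate $e_f(t,r)=e_f(t,0,r)$.

\subsection{A scalar estimate with integrable source}

\begin{lemma}[Scalar excess decay]\label{lem:scalar}
Let $a(t,x)$ be a measurable symmetric matrix with
$\Lambda^{-1}I\le a\le\Lambda I$. Let $Z\in C_tL^2\cap L^2H^1$ satisfy
$\partial_tZ-\Div(a\nabla Z)=f\in L^1$ in $Q_1$. For every $\rho\in(0,1/4]$
there is $\delta=\delta(\rho,\Lambda,d)>0$ with the following property. If
$\|a-a_*I\|_{L^1(Q_1)}\le\delta$ for a constant $a_*$, then
\[
 e_Z(0,\rho)\le C\rho\,e_Z(0,1)+C\rho^{-d}\|f\|_{L^1(Q_1)},
 \qquad C=C(\Lambda,d).
\]
\end{lemma}

\begin{proof}
First consider solutions $Z_0$ of the homogeneous equation with
$\|Z_0\|_{L^1(Q_{3/4})}\le1$. By the De Giorgi--Nash--Moser theorem
\cite[Chapter~VI]{Lie}, on $Q_{1/2}$ they are uniformly bounded,
equicontinuous and bounded in $L^2H^1$. Their limits as $\delta\to0$ solve a
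heat equation and are uniformly Lipschitz on $Q_{1/4}$. Thus, for small
$\delta$, all homogeneous solutions satisfy
\begin{equation}\label{eq:hom}
 \osc_{Q_\rho}Z_0\le C\rho\inf_k\|Z_0-k\|_{L^1(Q_{3/4})}.
\end{equation}
The spatial mollification $Z^\epsilon$ solves the equation in $Q_{3/4}$ with
right-hand side $f^\epsilon+\Div G_\epsilon$, where
$G_\epsilon=(a\nabla Z)^\epsilon-a\nabla Z^\epsilon\to0$ in $L^2$. Let
$Z_1,Z_2$ solve the equations with sources $f^\epsilon$ and $\Div G_\epsilon$
and zero initial and boundary values. Then $\sup_t\|Z_1\|_1\le\|f\|_1$ and
$\sup_t\|Z_2\|_2\to0$. Apply \eqref{eq:hom} to $Z^\epsilon-Z_1-Z_2$ and let
$\epsilon\to0$.
\end{proof}

\subsection{The two-scale blow-up}

\begin{proposition}[Regularity from closeness in mean]\label{prop:eps}
For $0<\alpha<\alpha_*$ there are $\varepsilon,C>0$, depending only on
$A,d,\alpha$, with the following property. Let $u$ be a local solution in
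$Q_2$ with $z(u)\le2$ and $|K-I|\le\varepsilon$. Suppose that
\[
 \sup_{-4<t\le0}\int_{B_2}|u(t)-\bar u|\le\varepsilon
\]
for a state $\bar u$ with $z(\bar u)=1$. Then
$\|u\|_{C_{t,x}^{\alpha/2,\alpha}(Q_{1/2})}\le C$.
\end{proposition}

\begin{proof}
Put $\varepsilon'=1/\log(1/\varepsilon)$. By Campanato's criterion, it suffices
to show that, for small $\varepsilon$,
\begin{equation}\label{eq:claim}
 e_u(t,x,r)\le\varepsilon'r^\alpha
 \quad\text{for }x\in B_1,\ r\in\{1,\tfrac12,\tfrac14,\dots\},\
 -1-\sqrt r\le t\le0.
\end{equation}
Suppose that this fails along a sequence of solutions with $\varepsilon\to0$.
We suppress the index and pass to subsequences without comment. Limits and
$o(\cdot)$ refer to this sequence.

\smallskip
\emph{Step 1: Rescaling.}
Let $r$ be the largest radius at which \eqref{eq:claim} fails, say at
$(t_0,x_0)$. Since $e_u\le C\varepsilon r^{-d}$, we have
$r^{d+1}\le C\varepsilon/\varepsilon'$. Put $\omega=\varepsilon'r^\alpha$ and
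$T_*=(\sqrt2-1)r^{-3/2}$. Then $r\to0$, $\omega\to0$ and
$\omega T_*\to\infty$.

Replace $u$ by $u(t_0+r^2t,x_0+rx)$. Rescaled times $t\ge-T_*$ correspond to
original times at least $-1-\sqrt{2r}$, where \eqref{eq:claim} holds for all
larger dyadic radii. Hence
\begin{equation}\label{eq:growth}
 e_u(0,1)>\omega,\qquad e_u(t,R)\le C\omega R^\alpha
 \quad(-T_*\le t\le0,\ 1\le R\le1/r).
\end{equation}
Summation over dyadic radii gives, in the same range,
\begin{equation}\label{eq:growth2}
 \bigl(|u(t)-(u(t))_1|\bigr)_R\le C\omega R^\alpha,\qquad
 |(u(t))_1-\bar u|\le C\varepsilon'.
\end{equation}
The states $\bar u$ converge to some $u^*$ with $z(u^*)=1$. After relabeling,
$u_1^*>0$. By \eqref{eq:growth2}, $u(t)\to u^*$ in $L^1_{\rm loc}$, uniformly
for $-T_*\le t\le0$.

\smallskip
\emph{Step 2: Compactness in slow time.}
Define
\[
 m=(u_2(0))_1+\omega,\qquad \tau=mt,\qquad
 v=\frac{u_2-(u_2(0))_1}\omega,\qquad
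 w=\frac{u_2}m=1-\frac\omega m+\frac\omega mv .
\]
Then $\omega\le m\le C$, and we may assume $\omega/m\to\ell\in[0,1]$. Fix a
cylinder $\cC=(-T,0)\times B_R$ in the variables $(\tau,x)$, with $R\ge1$. By
\eqref{eq:growth2} and $u_1^*>0$, Lemma~\ref{lem:slow} applies to
$u(R^2t,Rx)$, with $\Lambda$ depending on $R$, $T$ and $u^*$. Thus
\begin{equation}\label{eq:bounds}
 \nabla u/\omega\ \text{is bounded in }L^2(\cC),\qquad
 (u-(u)_R)/\omega\ \text{and}\ w\ \text{are bounded in }L^{q_*}(\cC).
\end{equation}
We also apply \eqref{eq:mean} to $u(R^2t,Rx)$ with both $\omega$ and $m$
replaced by $\omega R^\alpha$. Now $\Lambda$ is independent of $R$, and we get
\begin{equation}\label{eq:w-growth}
 (w(\tau))_R\le CR^\alpha\qquad\text{for }-R^{2-\alpha}\le\tau\le0.
\end{equation}
The equation for $u_2$ becomes
\begin{equation}\label{eq:v}
 \partial_\tau v=\Div\bigl(wK\nabla p_2/\omega\bigr).
\end{equation}
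Its flux is bounded in $L^1(\cC)$, and $v(0)$ is bounded in $L^1(B_R)$. Smooth
spatial averages of $v$ are therefore bounded. By \eqref{eq:bounds}, $v$ is
bounded in $L^{q_*}\cap L^2H^1$. The Aubin--Lions lemma \cite{JSimon} and
interpolation give, on every $\cC$,
\[
 v\to v_\infty,\qquad w\to w_\infty=1-\ell+\ell v_\infty\ge0
 \qquad\text{in }L^q(\cC).
\]

\smallskip
\emph{Step 3: Elimination of the fast mode.}
Let $\phi$ be smooth and nondecreasing, constant on $[0,1/4]$, and equal to the
identity on $[1/2,\infty)$. By \eqref{eq:chain} and \eqref{eq:flux},
$Z=\phi(z(u))$ satisfies
\[
 \partial_tZ-\Div(a\nabla Z)=f,\qquad |f|\le C|\nabla u|^2.
\]
Here $a=\lambda K$ where $z>1/4$, and $a=K$ elsewhere, since $\nabla Z=0$
there. This coefficient is uniformly elliptic. It tends to $\lambda(u^*)I$ in
$L^1_{\rm loc}$, uniformly in time. Fix $L\ge4R$ and apply
Lemma~\ref{lem:scalar} on $Q_L(t,0)$ with $\rho=R/L$. Since $e_Z\le Ce_u$,
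\eqref{eq:growth} gives, far enough along the sequence,
\begin{equation}\label{eq:fast}
 e_Z(t,R)\le CRL^{\alpha-1}\omega+C\iint_{Q_L(t,0)}|\nabla u|^2
 \qquad(-T_*/2\le t\le0).
\end{equation}
By Fubini's theorem and \eqref{eq:bounds} on a larger cylinder, the average of
the last term over $-T/m<t<0$ is $O(\omega^2)$. Divide by $\omega$, pass to
the limit, and then let $L\to\infty$. We conclude that
\begin{equation}\label{eq:Z-flat}
 (Z-(Z)_R)/\omega\to0\quad\text{in }L^1(\cC).
\end{equation}
Hence $\nabla Z/\omega\rightharpoonup0$. On the other hand, $D(\phi\circ z)(u)$
is bounded and converges in measure to $Dz(u^*)$. Let $\sigma^*$ be the root
at $u^*$. By \eqref{eq:dz},
$\nabla u_1/\omega\rightharpoonup-\sigma^*\nabla v_\infty$ in $L^2(\cC)$.
Therefore
\[
 \nabla p_2/\omega\rightharpoonup\nu\nabla v_\infty,\qquad
 \nu:=a_{21}(g_2-\sigma^*)>0.
\]
The limit of \eqref{eq:v} is the scalar equation
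\begin{equation}\label{eq:limit}
 \partial_\tau v_\infty=\nu\Div(w_\infty\nabla v_\infty)
 \qquad\text{in }(-\infty,0)\times\R^d.
\end{equation}

\smallskip
\emph{Step 4: The limit is constant.}
Suppose that $\ell>0$. By \eqref{eq:limit} and \eqref{eq:w-growth}, the
functions $R^{-\alpha}w_\infty(R^{2-\alpha}\tau,Rx)$ satisfy \eqref{eq:pme}
with $\Lambda$ independent of $R$. For $\alpha<\alpha'<\alpha_*$,
\eqref{eq:pme-holder} yields
\[
 |w_\infty(\tau,x)-w_\infty(\tau,x')|
 \le CR^{\alpha-\alpha'}|x-x'|^{\alpha'}
\]
for all large $R$. Thus $\nabla v_\infty=0$.

If $\ell=0$, then \eqref{eq:limit} is the heat equation. By
\eqref{eq:growth2}, $(|v_\infty-(v_\infty)_1|)_R\le CR^\alpha$ at each time.
A smooth average of $v_\infty$ at scale $R$ therefore has time derivative
$O(R^{\alpha-2})$. It follows that $e_{v_\infty}(\tau,R)\le CR^\alpha$ for
$\tau<0$. The interior gradient estimate gives
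$|\nabla v_\infty|\le CR^{\alpha-1}$ on $B_{R/2}$, so again
$\nabla v_\infty=0$.

In both cases \eqref{eq:limit} shows that $v_\infty$ is a constant.

\smallskip
\emph{Step 5: Return to the final time.}
We need to recover $u$ from $Z$ and $u_2$. Let $c_Z$ be close to $1$ and let
$c_2\ge0$ be close to $u_2^*$. Since $u_1^*>0$ and $\partial_{u_i}z\asymp1$,
there is a state $k$ with $k_2=c_2$ and $z(k)=c_Z$. Moreover,
\begin{equation}\label{eq:recover}
 |u-k|\le C\bigl(|z(u)-c_Z|+|u_2-c_2|\bigr)
 \le C\bigl(|Z-c_Z|+|u_2-c_2|\bigr).
\end{equation}
Use this at each time with $c_Z=(Z)_R$ and $c_2=(u_2)_R$. By
\eqref{eq:Z-flat} and Step~4, $(u-(u)_R)/\omega\to0$ in $L^1(\cC)$. By
\eqref{eq:bounds}, the convergence holds in $L^q(\cC)$.

Fix $\kappa\in(0,1)$ and a cutoff in the variables $(\tau,x)$ that equals one
on $\cC$. Apply \eqref{eq:entropy} with
\[
 k_1=\max\{\mu_1,\omega\},\qquad
 k_2=\max\{(u_2(0))_1+\omega v_\infty,\ \kappa\omega\}.
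\]
Eventually $k_1=\mu_1\ge cm$, and $(u_1-k_1)/\omega\to0$ in $L^q$ on the
support of the cutoff. Also
\[
 c\kappa m\le k_2\le Cm,\qquad k_2\ge\kappa\omega,\qquad
 |u_2-k_2|\le\omega\bigl(|v-v_\infty|+\kappa\bigr).
\]
Here the constants may depend on $v_\infty$, $u^*$ and $\cC$, but not on
$\kappa$. Since $|\partial_t\zeta^2|\le Cm$ and $dt=d\tau/m$, we obtain
\begin{equation}\label{eq:final}
 \limsup\frac m{\omega^2}\Bigl(\sup_{-T/m\le t\le0}
 \int_{B_R}\frac{(u_2-k_2)^2}{u_2+k_2}
 +\int_{-T/m}^0\int_{B_R}|\nabla u|^2\Bigr)\le C\kappa .
\end{equation}
By \eqref{eq:mean}, $\int_{B_R}(u_2+k_2)\le Cm$ on this time interval. Since
$m\le C$, the interval contains any prescribed $[-L^2,0]$ once $T$ is large.
Apply Cauchy--Schwarz to the first term in \eqref{eq:final} and let
$\kappa\to0$. For every $L$ we find
\[
 e_{u_2}(0,1)=o(\omega),\qquad
 \iint_{Q_L}|\nabla u|^2=o(\omega^2/m)=o(\omega).
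\]
Now \eqref{eq:fast} at $t=0$, followed by $L\to\infty$, gives
$e_Z(0,1)=o(\omega)$. By \eqref{eq:recover}, $e_u(0,1)=o(\omega)$. This
contradicts \eqref{eq:growth}.
\end{proof}

\section{From the De Giorgi alternative to H\"older continuity}

\subsection{One-step oscillation reduction}

\begin{lemma}[The alternative]\label{lem:alternative}
Let $\alpha=\alpha_*/2$. There is $\eta=\eta(A,d)\in(0,1/2)$ with the following
property. If $u$ is a local solution in $Q_4$ with $z(u)\le1$ and
$|K-I|\le\eta$, then either
\begin{itemize}
\item[(a)] $z(u)\le1-\eta$ almost everywhere in $Q_\eta$, or
\item[(b)] $u$ satisfies the hypotheses of Proposition~\ref{prop:eps}.
\end{itemize}
\end{lemma}

\begin{proof}
Take a sequence with $\eta\to0$ for which both statements fail. By
Proposition~\ref{prop:H} and the chain rule,
\[
 Y=\tfrac18-\bigl(H-\tfrac12\bigr)_+^3\ge0
\]
is a weak supersolution of $\partial_tY=\Div(a\nabla Y)$. Here $a=\lambda K$
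on $\{H>1/2\}$ and $a=K$ elsewhere, so $a$ is uniformly elliptic. The weak
Harnack inequality \cite{Tru} bounds the integral of $Y$ over each compact
subset of $(-16,0)\times B_4$ by $C\operatorname{ess\,inf}_{Q_\eta}Y$. This
holds for small $\eta$, with $C$ independent of $\eta$. Since (a) fails, the
infimum tends to zero. Thus $z(u)\to1$ in measure.

By \eqref{eq:entropy} with $k_i=1$, $\nabla u$ is bounded in $L^2(Q_3)$. The
Aubin--Lions lemma gives a subsequence that converges in $L^2(Q_3)$ to a local
solution $\bar u$ with $K=I$ and $z(\bar u)=1$. For this limit, \eqref{eq:H}
forces $\theta(1-\theta)|\nabla\theta|^2=0$. Since $\nabla\theta$ also
vanishes almost everywhere on $\{\theta=0\}\cup\{\theta=1\}$, we get
$\nabla\bar u=0$. By the equation, $\bar u$ is a constant state.

Apply \eqref{eq:entropy} with $k_i=\max\{\bar u_i,\kappa\}$, $0<\kappa<1$, and
$\zeta=1$ on $Q_2$. The upper limit of the right-hand side is at most
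$C\kappa$. Letting $\kappa\to0$ gives $\sup_t\int_{B_2}|u-\bar u|\to0$. So (b)
eventually holds, a contradiction.
\end{proof}

\subsection{The continuity theorem}

\begin{theorem}[H\"older continuity]\label{thm:holder}
Let $d\ge1$, let $A$ be as in \eqref{eq:system}, and let $\Omega$ be a bounded
$C^1$ domain. There are $\beta=\beta(A,d)\in(0,1)$ and $C,R_\Omega>0$,
depending only on $A$ and $\Omega$, such that every weak solution is
continuous on $(0,T)\times\overline\Omega$ and has the following properties.
\begin{itemize}
\item[(i)] Let $x_0\in\overline\Omega$, $R\le R_\Omega$ and $R^2/M<t_0<T$. If
$s\le M$ on $(t_0-R^2/M,t_0]\times(\Omega\cap B_R(x_0))$, then on this set
\[
 |u(t,x)-u(t_0,x_0)|\le CM
 \Bigl(\frac{|x-x_0|+\sqrt{M(t_0-t)}}R\Bigr)^\beta .
\]
\item[(ii)] On $\{s>0\}$, $u$ is locally of class $C_{t,x}^{\alpha/2,\alpha}$
up to the boundary, for every $\alpha<\alpha_*(d)$.
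\item[(iii)] On $\{u_1u_2>0\}$, $u$ is classical. This holds up to the boundary
if $\Omega$ is smooth.
\end{itemize}
\end{theorem}

\begin{proof}
Take $\alpha$ and $\eta$ from Lemma~\ref{lem:alternative}. By reflection and
\eqref{eq:scaling}, continuity and (i) reduce to the estimate
\begin{equation}\label{eq:osc}
 \osc_{Q_r}u\le Cr^\beta\qquad(0<r\le1)
\end{equation}
for local solutions in $Q_4$ with $z\le1$ and $|K-I|\le\eta$. Put
\[
 \varrho=\frac{\eta\sqrt{1-\eta}}4,\quad R_j=\varrho^j,\quad
 M_j=(1-\eta)^j,\quad \mathcal Q_j=(-16R_j^2/M_j,0]\times B_{4R_j}.
\]
Choose $\beta\in(0,\alpha]$ with $1-\eta\le\varrho^\beta$, so that
$M_j\le R_j^\beta$.

Suppose that $z\le M_j$ on $\mathcal Q_j$, as is true for $j=0$. Then
\eqref{eq:osc} holds for $R_{j+1}\le r\le R_j$. Rescale $\mathcal Q_j$ to $Q_4$
by \eqref{eq:scaling} and apply Lemma~\ref{lem:alternative}. In case (a),
$z\le M_{j+1}$ on $\mathcal Q_{j+1}$, and we continue. In case (b),
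Proposition~\ref{prop:eps} and $M_j\le1$ give
\[
 \osc_{Q_r}u\le CM_j(r/R_j)^\alpha\le Cr^\beta\qquad(r\le R_j/2),
\]
and we stop. This proves \eqref{eq:osc}.

For (ii), apply Proposition~\ref{prop:eps} after rescaling small cylinders.
Its hypotheses hold locally uniformly on $\{s>0\}$ because $u$ is continuous.

For (iii), we freeze the entropy metric as in \cite[Section~13]{Bothe}. Near a
point with positive state $u^*$, put $D=\diag(\pi_i/u_i^*)^{1/2}$. The vector
$Du$ solves a linear divergence system with H\"older continuous coefficient
$D\diag(u)AD^{-1}$. At $u^*$ this coefficient is the positive definite matrix
$D^{-1}SD^{-1}$, so the system is strongly parabolic nearby. For such systems,
interior and conormal Schauder theory gives H\"older continuous first
derivatives in $x$. A second application gives H\"older continuous
$\partial_tu$ and $\nabla^2u$; see \cite[Lemma~13.2]{Bothe}.
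\end{proof}

\section{Persistence of both layers in dimensions one and two}

\begin{theorem}[No rupture of a single layer]\label{thm:positive}
Let $d\le2$, let $\Omega$ be bounded and smooth, and let $u$ be a weak solution
on $(0,T)$. Let $0<t_0<t_1<T$. Suppose that $u_1(t_0),u_2(t_0)>0$ on
$\overline\Omega$ and that $u_1+u_2>0$ on $[t_0,t_1]\times\overline\Omega$.
Then $u_1,u_2>0$ on $[t_0,t_1]\times\overline\Omega$, and $u$ is classical
there.
\end{theorem}

\begin{proof}
Otherwise we may assume that $t_1$ is the first time at which a component, say
$u_2$, has a zero. Then $u$ is classical on $[t_0,t_1)\times\overline\Omega$
and has zero normal derivative. Constants below may depend on $u$, but are
uniform as $t\uparrow t_1$. In particular, $c\le s\le C$.

\smallskip
\emph{Step 1: The root coordinate is Lipschitz.}
Since $\alpha_*(d)>1/2$ for $d\le2$, Theorem~\ref{thm:holder}(ii) gives
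$u\in C^{\alpha/2,\alpha}_{t,x}([t_0,t_1]\times\overline\Omega)$ for some
$\alpha>1/2$. For a constant state $k$, the function
$\Psi=\frac12(u-k)\cdot S(u-k)$ has $\Psi_i=\pi_i(A(u-k))_i$ and
$\fQ_\Psi=\sum_i\pi_iu_i|\nabla p_i|^2$. By \eqref{eq:Qz},
\[
 |\fQ_z|\le C\min\{u_1,u_2\}|\nabla u|^2\le C\fQ_\Psi .
\]
Test \eqref{eq:chain} with a squared cutoff and take $k=u(t,x)$. For small
cylinders, intersected with $\Omega$, we get
\begin{equation}\label{eq:morrey}
 \iint_{Q_r(t,x)}|\fQ_z|\le Cr^{-2}\iint_{Q_{2r}(t,x)}|u-k|^2
 \le Cr^{d+2\alpha}.
\end{equation}
The function $z$ solves the Neumann problem for
$\partial_tz-\Div(\lambda\nabla z)=-\fQ_z$, where $\lambda\ge c$ is H\"older
continuous. The Gaussian upper bound \cite{Dan} and the conormal gradient
estimate \cite{Lie} show that its Green function satisfies
\[
 |\nabla_xG(t,x;t',x')|\le C\bigl(|x-x'|+\sqrt{t-t'}\bigr)^{-d-1}.
\]
Put $t_*=(t_0+t_1)/2$. Duhamel's formula, a dyadic decomposition and
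\eqref{eq:morrey} yield
\[
 |\nabla z|\le C+C\sum_{j\ge0}2^{-j(2\alpha-1)}\le C
 \qquad\text{on }[t_*,t_1)\times\overline\Omega .
\]

\smallskip
\emph{Step 2: Comparison for the second coordinate.}
The vector field $X=(u_1/\pi_1,\sigma u_2/\pi_2)$ is a right eigenvector of
$\diag(u)A$ for $\lambda$. It is smooth up to the half-axis
$\{u_2=0,\ u_1>0\}$ and tangent to it. Let $y(u)$ be the height at which the
integral curve of $X$ through $u$ crosses the line $u_1=1$. For small
$\delta>0$, this function is smooth on $\{c\le s\le C,\ 0\le u_2\le\delta\}$,
with $y\asymp u_2$ and $Dy\,X=0$. Thus $Dy$ is a left eigenvector for the other
eigenvalue $\lambda_-=u_1u_2\det A/\lambda\ge0$. Since $y$ vanishes on the
axis, so does $D^2y[X,X]$. Hence $|D^2y[X,X]|\le Cy$.

Where $u_2<\delta$ we have $\partial_ty=\Div(\lambda_-\nabla y)-\fQ_y$. At a
spatial local minimum, $\nabla y=0$ and $\Delta y\ge0$. This also holds on
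$\partial\Omega$, by the Neumann condition. At such a point
$\nabla u=X\otimes\nabla z/(Dz\,X)$, and therefore
\[
 \partial_ty\ge-\fQ_y
 =-\lambda\frac{D^2y[X,X]}{(Dz\,X)^2}|\nabla z|^2\ge-C_0y .
\]
Fix $t'<t_1$. The minimum of $e^{(C_0+1)t}y$ on
$\{u_2\le\delta,\ t_*\le t\le t'\}$ must then be attained where $t=t_*$ or
$u_2=\delta$. This bounds $u_2$ from below independently of $t'$, a
contradiction.
\end{proof}

\section{Smoothing and exponential convergence}

Let $\Omega$ be bounded and smooth, with $d\ge1$ arbitrary. The mean $\bar u$
of a weak solution over $\Omega$ is conserved. Put $\cM=\int_\Omega s$, assume
$\cM>0$, and define
\[
 \Phi(t)=\cM^{2/(d+2)}t^{-d/(d+2)}+\cM .
\]

\begin{theorem}[Smoothing and uniform convergence]\label{thm:decay}
Every weak solution on $(0,\infty)$ satisfies
$\|u(t)\|_\infty\le C(A,\Omega)\Phi(t)$. If $\bar u_1,\bar u_2>0$, then
\[
 \|u(t)-\bar u\|_\infty\le Ce^{-ct}\qquad(t\ge1),
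\]
with constants depending only on $A$, $\Omega$ and $\bar u$. In particular, $u$
is positive and classical after a time depending only on these data.
\end{theorem}

\begin{proof}
By an arbitrarily small time shift, we may assume that $u$ is bounded near
$t=0$. Then $\Lambda=\sup_{0<t\le T}\|s(t)\|_\infty/\Phi(t)$ is finite for each
$T<\infty$. Choose $(t_0,x_0)$ with $s(t_0,x_0)\ge\Lambda\Phi(t_0)/2$, and put
$M=2\Lambda\Phi(t_0)$. Then $s\le M$ on $[t_0/2,t_0]\times\Omega$. Apply
Theorem~\ref{thm:holder}(i) with $R=\min\{R_\Omega,\sqrt{Mt_0/2}\}$. It gives
$s(t_0)\ge M/8$ on $\Omega\cap B_{cR}(x_0)$, so $MR^d\le C\cM$. For either
value of $R$ this means $M\le C\Phi(t_0)$. Hence $\Lambda\le C$.

Let $\mathcal H=\sum_i\pi_i\int_\Omega h(u_i|\bar u_i)$. The identity in the
proof of Lemma~\ref{lem:entropy}, with $\chi=1$, and Poincar\'e's inequality
give
\[
 \mathcal H'\le-c\|\nabla u\|_2^2\le-c\,\mathcal H .
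\]
For $t\ge1$ the solution is uniformly bounded, so
$\|u-\bar u\|_2^2\le C\mathcal H\le Ce^{-ct}$. Interpolation with the uniform
$C^\beta(\overline\Omega)$ bound gives uniform exponential convergence. The
last assertion follows from Theorem~\ref{thm:holder}(iii).
\end{proof}

\begin{corollary}[Measure data]
For every pair $u^0$ of finite nonnegative measures on $\overline\Omega$, there
is a global weak solution with $u(t)\to u^0$ weakly-$*$ as $t\downarrow0$. It
is locally H\"older continuous on $(0,\infty)\times\overline\Omega$.
\end{corollary}

\begin{proof}
Approximate $u^0$ by bounded data with the same masses, and take the solutions
of \cite{LM23}. On compact intervals of positive times they are uniformly
bounded and equicontinuous by Theorems~\ref{thm:decay} and~\ref{thm:holder}.
They are bounded in $L^2H^1$ there by the entropy identity. A subsequence thus
converges to a weak solution. Formula \eqref{eq:chain} for
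$\Psi=\frac12u\cdot Su$ gives
$\int_t^{2t}\int_\Omega u_i|\nabla p_i|^2\le C\cM\Phi(t)$. Hence
\[
 \int_t^{2t}\int_\Omega u_i|\nabla p_i|\le C\cM\sqrt{t\Phi(t)}
 \le C(\cM)\,t^{1/(d+2)}\qquad(t\le1).
\]
After dyadic summation, the approximations satisfy
$|\int\varphi\,(u(t)-u(0))|\le C\|\nabla\varphi\|_\infty t^{1/(d+2)}$ for
$\varphi\in C^1(\overline\Omega)$. This bound passes to the limit.
\end{proof}

\section{Conclusion}

Bounded weak solutions of the two-species system \eqref{eq:system}, including
the thin film Muskat problem, are H\"older continuous for all coefficients and
in all dimensions. One root coordinate handles both degeneracies. A power of
it is a subsolution, which reduces the oscillation at vacuum. Near an axis, its
equation removes the fast mode and leaves a scalar porous medium flow. In the
physical dimensions, the resulting exponent is large enough to exclude the
rupture of a single layer.

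We do not prove uniqueness of weak solutions, and we do not exclude the
formation of vacuum from positive data. Finite-energy solutions that are not
known to be locally bounded, and systems with three or more species, are also
outside these results.

\end{document}
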